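\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fitt}{Fitt}
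\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Rec}{Rec}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Refined Stark conjectures and denominators]{Refined abelian Stark conjectures and the denominators of Rubin-Stark elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce the refined class number formula of Mazur-Rubin and Sano, at every prime, from Stark's conjecture over $\Q$ and any asymptotic improvement of the two trivial bounds for the denominators of Rubin-Stark elements. For extensions of exponent $p$ we also deduce the formula from the Rubin-Stark conjecture for the element concerned and for cyclic extensions with ramification prime to $p$. As an application, Popescu's conjecture for all number fields implies the refined formula.
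\end{abstract}

\maketitle

\section{Introduction}

In \cite{Sa}, Sano extended Darmon's refined class number formula to a conjectural congruence between Rubin-Stark elements of different ranks, attached to a tower $L'/L/k$ with $L'/k$ abelian (Conjecture \ref{mrs} below). Mazur and Rubin found it independently (\cite{MR}). Assuming the Rubin-Stark conjecture (\cite{R}), Sano deduced its $p$-part, for $p\nmid[L:k]$, from the leading term conjecture and two auxiliary conjectures (\cite[Theorem 3.22]{Sa}). Burns, Kurihara and Sano removed the auxiliary conjectures and the condition on $p$ (\cite[Theorem 1.1]{BKS}), and thereby settled the function field case. For number fields, Bullach, Burns, Daoud and Seo proposed a way to derive the leading term conjecture from the Rubin-Stark conjecture (\cite{BBDS}), and Bullach and Burns obtained results of this kind (\cite{BB}). These arguments start from the exact integrality of the elements concerned.

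Here we ask how much integrality is really needed. The failure of a Rubin-Stark element for $K/k$ to lie in Rubin's lattice is measured by a cyclic Galois module, which we call its defect. Stark's conjecture over $\Q$ makes the defect finite. Its rank is trivially at most $[K:k]$, and the strong Stark conjecture, which contains no congruence between $L$-values, bounds its exponent by $[K:k]$. Our main theorem (Theorem \ref{main}) says that \emph{any} saving in these two bounds is enough. If, over every number field $k$, the rank and the exponent are $o([K:k])$, then the refined class number formula holds for all towers, and so do the Rubin-Stark conjecture and the leading term conjecture. There is no restriction on $p$, and the bounds are needed only along tame cyclic twists of a fixed extension. Section \ref{sharp} shows that neither bound is formally superfluous.

Our second theorem (Theorem \ref{second}) restricts the family of fields instead. Keep Sano's condition $p\nmid[L:k]$, and suppose that the $p$-part of $\Gal(L'/L)$ has exponent $p$. Then the leading term conjecture in his theorem can be replaced by the Rubin-Stark conjecture for \emph{cyclic extensions whose ramification indices are prime to $p$}. Thus the congruences at ramified places are forced by extensions in which such ramification never occurs.

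As an application, we show that Popescu's weakening of Rubin's conjecture (\cite{Po}), assumed for all number fields, implies Rubin's conjecture and the refined formula (Corollary \ref{pop}).

Both theorems are conditional, and we prove no new case of Stark's conjecture. Their hypotheses concern all number fields, since the proofs change the base field. We have not been able to remove the condition on the exponent from Theorem \ref{second}.

The proofs run as follows. The obstruction to the leading term conjecture is a function $u$ on Artin characters. Up to explicit factors, it has the same denominators as the Rubin-Stark elements. In a cyclic tower, a non-integral element with integral character values gains a factor $p$ in its denominator at each layer, so a saving in the denominators propagates down to exact integrality. This misses the cyclotomic characters and the signs at real places, which we recover by Brauer induction and by dihedral extensions. For Theorem \ref{second}, we use Brauer induction with $p$ inverted to move the ramified part of a congruence to a CM field, where the work of Dasgupta, Kakde and Silliman applies (\cite{DKS}). The use of auxiliary primes to remove Euler factors comes from \cite{BBDS} and \cite{DKS}. The condition $o(p^n)$ is the one familiar from admissible measures (\cite{AV}).

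Section \ref{alg} collects the algebra. In \S\ref{conj} we state the conjectures and the theorems. Theorem \ref{second} is proved in \S\ref{modp}, and Theorem \ref{main} in \S\ref{proof}. The application and the examples are in \S\ref{appl}.

\begin{notation}
We fix a prime $p$ and an isomorphism $\C\simeq\C_p$. We write $\cO$ for the valuation ring of $\C_p$ and $\fm$ for its maximal ideal, and we normalize the valuation by $\val(p)=1$. An element of $\C_p[G]$ is \emph{integral} if it lies in $\Z_p[G]$.

The absolute Galois group of a number field $k$ is $\Gamma_k$, and $\Gamma=\Gamma_\Q$. A \emph{character} is a continuous homomorphism of finite order to $\C_p^\times$, and $R(G)$ is the ring of virtual characters of a finite or profinite group $G$. The $p$-part of $g\in G$ is $g_p$. A real place which becomes complex is counted as ramified, with index $2$, and $c_v$ is complex conjugation at $v$.
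\end{notation}

\section{Algebra}\label{alg}

\subsection{Group rings}

Let $C_n$ be cyclic of order $p^n$ with generator $\gamma$. For $f\in\Q_p[C_n]$ and $j\le n$, let $f_j$ be the image of $f$ in $\Q_p[C_j]$.

\begin{lemma}\label{grow}
Suppose that $\psi(f)\in\cO$ for every character $\psi$ of $C_n$. If $p^{n-j}f$ is integral, then so is $f_j$.
\end{lemma}

\begin{proof}
It suffices to show that if $f_j$ has exact denominator $p^c$ with $c\ge1$, then $f_{j+1}$ has exact denominator $p^{c+1}$. Let $e$ be the idempotent of the subgroup of order $p$ in $C_{j+1}$. The coefficients of $ef_{j+1}$ are those of $f_j$ divided by $p$. The ring $(1-e)\Z_p[C_{j+1}]\simeq\Z_p[\mu_{p^{j+1}}]$ is integrally closed, so it contains $(1-e)f_{j+1}$. Hence this second component has denominator at most $p$.
\end{proof}

\begin{proposition}\label{descent}
Let $(a_j)_{j\ge j_0}$ and $(b_j)_{j\ge j_0}$ be sequences of positive integers which are $o(p^j)$. Then the following holds for all large $n$. Let $f\in\Q_p[C_n]$, and suppose for $j_0\le j\le n$ that
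\begin{itemize}
\item[(a)] $m_jf_j$ is integral for some positive integer $m_j\le a_j$;
\item[(b)] $P_j(\gamma-1)f_j$ is integral for some distinguished polynomial $P_j$ of degree at most $b_j$.
\end{itemize}
Then $f_0\in\Z_p$.
\end{proposition}

\begin{proof}
Increase $j_0$ so that $b_j<p^{j-1}(p-1)$ for $j\ge j_0$. If $\psi$ has order $p^j$ with $j\ge j_0$, then $\val P_j(\psi(\gamma)-1)<1$, so $\psi(pf)\in\cO$ by (b). The other characters are controlled by (a) for $j_0$. So there is $c\ge1$, independent of $n$ and $f$, such that all character values of $p^cf$ lie in $\cO$.

Fix $j\ge j_0$ with $cb_j\le p^{j-c}$. If $n$ is large, then $a_n\le p^{n-j}$, so $p^cf_j$ is integral by (a) and Lemma \ref{grow}. Put $X=\gamma-1$. The class of $f_j$ modulo $\Z_p[C_j]$ is killed by $p^c$ and by $P_j(X)$, hence by $X^{cb_j}$. Since $p^c$ divides $\binom{p^j}{i}$ for $1\le i\le p^{j-c}$, this class is killed by the norm element $N=\sum_{i\ge1}\binom{p^j}{i}X^{i-1}$. Thus $Nf_j=f_0N$ is integral.
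\end{proof}

The next lemma rests on the known structure of the graded ring of an elementary abelian group (see \cite{Pa}).

\begin{lemma}\label{elem}
Let $P$ be an abelian group of exponent dividing $p$, let $W$ be an unramified extension of $\Z_p$, and let $I$ be the augmentation ideal of $W[P]$. If $a\in I$ and $\val\psi(a)>d/(p-1)$ for every character $\psi$ of $P$, then $a\in I^{d+1}$.
\end{lemma}

\begin{proof}
Put $x_i=\gamma_i-1$ for a basis $\gamma_1,\dots,\gamma_n$ of $P$. The relation $(1+x_i)^p=1$ gives $x_i^p\in-px_i(1+I)$. Hence $pI\subset I^p$ and $x_i^px_j-x_ix_j^p\in I^{p+2}$.

Suppose that $a\in I^s$ with $1\le s\le d$, and write $a\equiv F(x_1,\dots,x_n)$ modulo $I^{s+1}$ with $F$ a form of degree $s$. If $\psi(\gamma_i)=\zeta_p^{t_i}$, then $\psi(a)\equiv F(t)(\zeta_p-1)^s$ modulo $(\zeta_p-1)^{s+1}$. So $F\bmod p$ vanishes on $\F_p^n$. Being homogeneous, it lies in the ideal generated by the forms $X_i^pX_j-X_iX_j^p$. Therefore $a\in I^{s+1}$.
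\end{proof}

\subsection{Induction theorems}

Let $G$ be a finite group. We use the theorems of Brauer and Solomon (\cite[Chapter 8]{I}). Applied at the primes different from $p$, they show that $1$ is a $\Z[1/p]$-combination
\begin{itemize}
\item[(B)] of characters induced from subgroups $P\times Q$, where $P$ is a cyclic $p$-group and $Q$ is nilpotent of order prime to $p$;
\item[(S)] of permutation characters $\Ind_B^G1$, where $B$ has a normal cyclic Sylow $p$-subgroup.
\end{itemize}

\begin{lemma}\label{gen}
{\rm(i)} If $x\in R(G)[1/p]$ vanishes at all $g$ with $g_p=1$, then $x$ is a $\Z[1/p]$-combination of elements $\Ind_H^G(\chi(\psi-1))$, where $\chi$ and $\psi$ are characters of $H$, of order prime to $p$ and of $p$-power order respectively.

{\rm(ii)} An integer-valued class function which depends only on $\langle g_p\rangle$ lies in $R(G)[1/p]$.
\end{lemma}

\begin{proof}
By (B) and the projection formula we may assume that $G=P\times Q$. In (i) we have $x=\sum_\psi\psi\otimes\rho_\psi$ with $\sum_\psi\rho_\psi=0$, and $Q$ is monomial. In (ii) the function is an integral combination of characteristic functions of subgroups of $P$.
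\end{proof}

The following variant of Brauer's theorem is of a type used by Deligne and Henniart (\cite[\S2]{DH}). We include a proof.

\begin{lemma}\label{brauer}
Let $N$ be a normal subgroup of $G$ such that $G/N$ is cyclic or of prime power order. Let $J\subset R(G)$ be spanned by the $\Ind_H^G\chi$, where $\chi$ is a character of $H$ which is nontrivial on $H\cap N$. Then $R(G)=J+R(G/N)$.
\end{lemma}

\begin{proof}
The group $J$ is an $R(G/N)$-module, and the claim is that $J$ is the kernel of taking $N$-invariants. We use induction on $|G|$. Nilpotent groups are monomial, so we may assume that $G$ is not nilpotent.

Call a proper subgroup $H$ a supplement if $HN=G$, and put $x_H=\Ind_H^G1$. Let $J'\subset R(G/N)$ be the ideal induced from proper subgroups of $G/N$. By Brauer's theorem and the inductive hypothesis,
\begin{equation}\label{span}
R(G)=J+J'+\sum_Hx_HR(G/N),
\end{equation}
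where $H$ runs over the supplements. The inductive hypothesis also gives $(x_H-1)J'\subset J$, and $x_{H'}\equiv x_H\pmod J$ for supplements $H'\subset H$.

We claim that all the $x_H$ are congruent modulo $J$. If $G/N$ has prime power order, this follows from Sylow's theorem. Let $G/N$ be cyclic, and let $Y$ be the set of elements which generate it. Every supplement meets $Y$. Let $Y_1$ be the set of $h\in Y$ for which $x_{\langle h\rangle}$ lies in a given class modulo $J$. Put $\theta=\prod_\ell(1-\xi_\ell)$, where $\ell$ runs over the primes dividing $|G/N|$ and $\xi_\ell$ is a character of $G/N$ of order $\ell$. Then $\theta$ vanishes outside $Y$, and $\langle\theta,1\rangle=1$. On every proper subgroup, the class function $\theta1_{Y_1}$ equals $\theta$ or $0$. By Brauer's characterization it is a virtual character. The set $Y_1$ is stable under powers prime to $|G|$, so it occupies the same proportion $t$ of each coset of $N$ in $Y$. Then $t=\langle\theta1_{Y_1},1\rangle$ is an integer. So $Y_1$ is empty or equal to $Y$, which proves the claim.

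If there is no supplement, we are done by (\ref{span}). Otherwise fix $x=x_H$, and write $1\equiv x\beta+\beta'$ with $\beta\in R(G/N)$ and $\beta'\in J'$. Taking $N$-invariants gives $\beta+\beta'=1$. Hence $1\equiv x\beta+x\beta'=x$, and (\ref{span}) completes the proof.
\end{proof}

\section{Conjectures}\label{conj}

\subsection{Notation}

A \emph{datum} $(K/k,S,T,V)$ consists of an abelian extension of number fields, with group $G=\cG_K$, and finite sets of places of $k$ such that
\begin{itemize}
\item $S$ contains the infinite places and the ramified places;
\item $T$ is disjoint from $S$, and the group $\cO_{K,S,T}^\times$ of $S$-units congruent to $1$ above $T$ is torsion-free;
\item $V$ is an ordered proper subset of $S$, consisting of $r$ places which split completely in $K$.
\end{itemize}
For a finite set $\Sigma$ of places, $X_{K,\Sigma}$ is the group of divisors of degree zero on the places of $K$ above $\Sigma$. We fix a place $w$ of $\overline\Q$ above each place $v$ of $k$. Put $U=\Z_p\otimes\cO_{K,S,T}^\times$. The \emph{Rubin-Stark element} $\ep\in\C_p\otimes\bigwedge^r_{\Z_p[G]}U$ is the element which the Dirichlet regulator sends to
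$$\lim_{s\to0}s^{-r}\Theta_{K,S,T}(s)\cdot\bigwedge_{v\in V}(w-w_0).$$
Here $\Theta_{K,S,T}$ is the equivariant $L$-function, and $w_0$ lies above $S\setminus V$. This definition requires no conjecture. Put
$$\im(\ep)=\{\Phi(\ep)\mid\Phi\in\textstyle\bigwedge^r\Hom_{\Z_p[G]}(U,\Z_p[G])\}.$$
Rubin's lattice $\bigcap^rU$ consists of the elements $a$ with $\im(a)\subset\Z_p[G]$. The $p$-part of the \emph{Rubin-Stark conjecture} asserts that $\ep\in\bigcap^rU$.

\subsection{The refined conjecture}

Take data $(L/k,S,T,V)$ and $(L'/k,S,T,V')$ with $L\subset L'$ and $V\supset V'$. Denote their elements by $\ep$ and $\ep'$, and their unit groups by $U$ and $U'$. Put $H=\Gal(L'/L)$, $r'=|V'|$, $d=|V|-|V'|$ and $I_H=\ker(\Z_p[\cG_{L'}]\to\Z_p[\cG_L])$. The local reciprocity map at $w$ gives
$$\varphi_v:U\longrightarrow I_H/I_H^2,\qquad a\mapsto\sum_{\sigma\in\cG_L}(\mathrm{rec}_w(\sigma a)-1)\sigma^{-1}.$$
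Put $\Rec=\pm\bigwedge_{v\in V\setminus V'}\varphi_v$, with the sign of the permutation $(V\setminus V',V')$ of $V$. It maps $\bigcap^rU$ to $(\bigcap^{r'}U)\otimes_{\Z_p[\cG_L]}I_H^d/I_H^{d+1}$. For $\Phi\in\bigwedge^{r'}\Hom(U',\Z_p[\cG_{L'}])$, let $\Phi^H$ be its restriction to $U$, using the isomorphism $\Z_p[\cG_{L'}]^H\simeq\Z_p[\cG_L]$ which sends $\sum_{\sigma\in H}\sigma$ to $1$.

\begin{conjecture}[Mazur-Rubin, Sano; $p$-part]\label{mrs}
The elements $\ep$ and $\ep'$ lie in Rubin's lattices, and for every $\Phi$ we have
\begin{equation}\label{cong}
\Phi(\ep')\equiv\Phi^H(\Rec(\ep))\pmod{I_H^{d+1}}.
\end{equation}
\end{conjecture}

\begin{remark}
This is the form of \cite[Conjecture 4]{Sa}, which goes back to Burns (\cite{B2}). It is equivalent to the equality $\mathrm N^{(r',d)}_{L'/L}(\ep')=i(\Rec(\ep))$ of \cite[Conjecture 3]{Sa} (compare \cite[\S5]{BKS}). Indeed, taking the coefficient of $1$ identifies Rubin's lattice with the $\Z_p$-dual of the module of the maps $\Phi$. The two sides of that equality then send $\Phi$ to the parts supported on $H$ of the two sides of (\ref{cong}). Translating $\Phi$ gives the other cosets. The case of two different sets $S\subset S'$ follows by \cite[Proposition 3.5]{Sa}.
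\end{remark}

\subsection{Statement of the results}

\begin{definition}
The \emph{defect} of a datum is the $\Z_p[G]$-module $D$ generated by $\ep$ in $(\C_p\otimes\bigwedge^rU)/\bigcap^rU$. We write $\den(K/k)$ for the supremum of the exponents of $D$, and $\rk(K/k)$ for the supremum of $\dim_{\F_p}D/pD$, over all $(S,T,V)$.
\end{definition}

Stark's conjecture over $\Q$ implies that $D$ is finite. We always have $\rk(K/k)\le[K:k]$. The strong Stark conjecture implies $\den(K/k)\le[K:k]$, since it says that the element $u_K$ below is a unit of the maximal order.

\begin{theorem}\label{main}
For every prime $p$, the following are equivalent.
\begin{itemize}
\item[(a)] For every abelian extension $K/k$ of number fields,
$$\den(KE/k)=o([E:k])\quad\text{and}\quad\rk(KE/k)=o([E:k]),$$
as $E$ runs over the tamely ramified cyclic $p$-extensions of $k$ and $[E:k]\to\infty$.
\item[(b)] Conjecture \ref{mrs} holds for all data.
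\item[(c)] The $p$-part of the leading term conjecture holds for every abelian extension of number fields.
\end{itemize}
\end{theorem}

\begin{theorem}\label{second}
Assume the $p$-part of the Rubin-Stark conjecture for all cyclic extensions of number fields whose ramification indices are prime to $p$. Suppose that $p\nmid[L:k]$, that the Sylow $p$-subgroup of $H$ is killed by $p$, and that $\ep'$ lies in Rubin's lattice. Then Conjecture \ref{mrs} holds.
\end{theorem}

In Theorem \ref{main}, the implication (c)$\Rightarrow$(b) is \cite[Theorem 1.1]{BKS}, and (b)$\Rightarrow$(a) is trivial. We have to prove (a)$\Rightarrow$(c).

\subsection{The leading term conjecture}

For a Galois extension $K/k$ with group $G$, the $p$-part of the leading term conjecture asserts the vanishing of a canonical class in
$$K_0(\Z_p[G],\C_p)=\Hom(R(G),\C_p^\times)/\mathrm{Det}(\Z_p[G]^\times).$$
These classes are compatible with passage to subgroups and to quotients (\cite[Proposition 4.1]{BF}, \cite[\S2]{B1}). The maps on the groups $\Z_p[G]^\times$ induced by quotients are surjective. So, using a cofinal tower of Galois extensions of $\Q$, we can choose one homomorphism
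$$u:R(\Gamma)\longrightarrow\C_p^\times$$
such that $u_k(\rho):=u(\Ind_{\Gamma_k}^\Gamma\rho)$ represents the class for every $K/k$. For abelian $K/k$, let $u_K\in\C_p[G]^\times$ be the element with $\chi(u_K)=u_k(\chi)$ for all $\chi$.

We normalize $u$ (up to inversion and duality) so that the zeta element $z_{K/k,S,T}$ of \cite{BKS} is $u_K$ times a $\Z_p[G]$-basis of the determinant of the Weil-\'etale complex (see \cite[\S3]{BKS}). Thus the conjecture says that $u_K\in\Z_p[G]^\times$. We use the following known facts.

\begin{itemize}
\item[(F1)] If $\rho$ is rational-valued, then $u(\rho)\in\cO^\times$. This follows from the analytic class number formula and Artin's induction theorem. In particular, if $u_k(\chi)\in\cO$ for all $\chi$ in a Galois conjugacy class over $\Q$, then these values are units. So $u_K$ is a unit as soon as it is integral.
\item[(F2)] If $k=\Q$, then $u_K\in\Z_p[G]^\times$ (\cite{BG}, \cite{F}). If $k$ is totally real and $K$ is CM with complex conjugation $c$, then the image of $u_K$ modulo $1+c$ is a unit of $\Z_p[G]/(1+c)$ (\cite[Theorem 1 and \S1.1]{DKS}).
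\item[(F3)] The elements $\ep^\alg:=u_K^{-1}\ep$ satisfy Conjecture \ref{mrs}. Moreover $\im(\ep^\alg)$ is the $r$-th Fitting ideal of a module which is an extension of $\Z_p\otimes X_{K,S}$ by the $p$-part of the $(S,T)$-class group of $K$.
\end{itemize}
The statements in (F3) are \cite[Theorems 1.1 and 1.5]{BKS} with $z_{K/k,S,T}$ replaced by the basis $u_K^{-1}z_{K/k,S,T}$. The proofs there use the leading term conjecture only to know that the zeta element is a basis. See also \cite[\S2.4]{BKS2} and \cite{BMS} for the elements attached to an arbitrary basis.

For a nonempty finite set $\Sigma$ which contains the ramified places, put $F_{K,\Sigma}=\Fitt^0_{\Z_p[G]}(\Z_p\otimes X_{K,\Sigma})$.

\begin{lemma}\label{fitt}
For every datum we have $\im(\ep)\subset u_KF_{K,S\setminus V}$. Given $\Sigma$ and a suitable $T$ disjoint from it, there is a datum with $S\setminus V=\Sigma$ and trivial $(S,T)$-class group, and then equality holds. For such a datum, the annihilator of the defect multiplies $u_KF_{K,\Sigma}$ into $\Z_p[G]$.
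\end{lemma}

\begin{proof}
We have $X_{K,S}\simeq X_{K,S\setminus V}\oplus\Z[G]^r$, so the inclusion and the equality follow from (F3). Let $V$ consist of the infinite places outside $\Sigma$ and of enough completely split primes. By Chebotarev's theorem, the primes of $K$ above the latter can be made to generate the ray class group modulo $T$.
\end{proof}

\section{Congruences modulo the maximal ideal}\label{modp}

\subsection{Removing the ramification}

\begin{proposition}\label{unr}
Suppose that $u_k(\chi\psi)/u_k(\chi)\in1+\fm$ whenever $k$ is a number field, $\chi$ has order prime to $p$, and $\psi$ has $p$-power order and is unramified at every place. Then the same holds for every $k$, every $\chi$, and every $\psi$ of $p$-power order.
\end{proposition}

\begin{proof}
The group $\C_p^\times/(1+\fm)$ is uniquely $p$-divisible, so $u$ induces a homomorphism $\bar u$ from $R(\Gamma)[1/p]$ to it. It suffices to show that $\bar u(x)=1$ whenever $x$ vanishes at all $g$ with $g_p=1$.

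We use two facts. Distinct decomposition groups in $\Gamma$ intersect trivially (\cite[Chapter XII, \S1]{NSW}), so an element commuting with a nontrivial element of $D_w$ lies in $D_w$. Also, the quotient of $D_w$ by the inertia group $I_w$ is torsion-free. For infinite $w$ we put $I_w=D_w$.

\emph{Step 1. If $x(g)=0$ whenever $g_p$ lies in an inertia group, then $\bar u(x)=1$.}

Let $x$ factor through the finite group $G=\Gamma/\Gamma_1$. Put
$$Z=\bigcup_w(I_w\setminus\Gamma_1),\qquad Z'=\{g_p^{p^a}\mid x(g)\ne0,\ 1\le p^a\le|G|\}.$$
Both sets are compact, since only finitely many places of $\Q$ ramify in $G$. They are disjoint. Indeed, if $g_p^{p^a}\in I_w\setminus\Gamma_1$, then $g\in D_w$, so $g_p\in I_w$ and $x(g)=0$. Choose a finite quotient $\widetilde G$ of $\Gamma$ above $G$ in which their images are disjoint. By (S), it suffices to treat $\Ind_B^{\widetilde G}(x|_B)$, where $B\subset\widetilde G$ has a normal cyclic Sylow $p$-subgroup $P$.

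Suppose that $P$ meets the image of $Z$. Let $P_1$ be the smallest subgroup of $P$ with nontrivial image in $G$. Its generators lie in the image of $Z$. Let $h\in B$. If $h_p$ is trivial in $G$, then $x(h)=0$. Otherwise some $h_p^{p^a}$ with $p^a\le|G|$ generates $P_1$, and again $x(h)=0$. So $x|_B=0$.

Suppose that $P$ does not meet the image of $Z$. Apply Lemma \ref{gen}(i) to the image of $B$ in $G$. This writes $\Ind_B^{\widetilde G}(x|_B)$ in terms of inductions of $\chi(\psi-1)$ from groups $\Gamma_{k}$ which map into $B$, with $\psi$ trivial on $\Gamma_k\cap\Gamma_1$. If $\tau\in\Gamma_k$ lies in an inertia group, then $\tau_p$ maps into $P$, so $\tau_p\in\Gamma_1$ and $\psi(\tau)=1$. Thus every $\psi$ is unramified, and the hypothesis applies.

\emph{Step 2. The general case.}

Let $c$ be a complex conjugation. If $p$ is odd, then $x(c)=0$. If $p=2$, we arrange this by subtracting $\frac12x(c)(1-\kappa)$ for an odd quadratic Dirichlet character $\kappa$. This is allowed by (F2). Again let $x$ factor through $G=\Gamma/\Gamma_1$, and let $\ell$ be a prime ramified in $G$, with decomposition group $D_\ell$.

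Let $\Gamma^+$ be the Galois group of the maximal totally real extension of $\Q$. By weak approximation, each finite extension of $\Q_\ell$ is $k\otimes\Q_\ell$ for a totally real field $k$, which can be taken to split completely at any given prime $\ell'\ne\ell$. A character of the local field extends to a totally even character of $\Gamma_k$ (\cite[Chapter X]{AT}). By Brauer's theorem for $D_\ell$, there is therefore $y'\in R(\Gamma^+)[1/p]$ with $y'=x$ on $D_\ell$.

Choose a totally real Galois field $N_0$ with $D_\ell\cap\Gamma_{N_0}\subset\Gamma_1$. For each prime $\ell'\ne\ell$ ramified in $N_0$, choose another such field $N_{\ell'}$ in which $\ell'$ splits completely. Put $e(g)=1$ if $g_p$ acts nontrivially on every one of these fields, and $e(g)=0$ otherwise. By Lemma \ref{gen}(ii), $e\in R(\Gamma^+)[1/p]$. Put $y_\ell=\kappa ey'$, where $\kappa$ is an odd quadratic Dirichlet character split at $\ell$.

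By Lemma \ref{gen}(i), $y_\ell$ is a combination of inductions of $\kappa\chi(\psi-1)$ from totally real fields, with $\chi$ and $\psi$ totally even and $\psi$ of $p$-power order. So $\bar u(y_\ell)=1$ by (F2).

On $D_\ell$ we have $y_\ell=ex=x$, because $e(g)=0$ forces $g_p\in\Gamma_1$ there. Also $y_\ell(g)=0$ if $g_p$ lies in an inertia group at a place not above $\ell$, since $g_p$ then fixes one of the chosen fields. Finally, if $1\ne g_p\in I_w$, then $g\in D_w$. It follows that $x-\sum_\ell y_\ell$ satisfies the condition of Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{second}}

Let $\chi$ be a character of order prime to $p$ over any number field $k$, and let $\psi$ be an unramified character of $p$-power order. Let $K/k$ be the cyclic extension cut out by $\chi\psi$. Write $G=\Delta\times P$, where $P$ is the Sylow $p$-subgroup. Let $\Sigma$ consist of the ramified places and one unramified place $v_0$ with decomposition group $G$. Then
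$$X_{K,\Sigma}\simeq\bigoplus_{v\in\Sigma\setminus\{v_0\}}\Z[G/G_v].$$
Each of these decomposition groups $G_v$ meets $\Delta$ nontrivially. So the component of $F_{K,\Sigma}$ at the faithful characters of $\Delta$ is the unit ideal. By Lemma \ref{fitt} and the assumption, this component of $u_K$ is integral. It is a unit by (F1). Hence $u_k(\chi\psi)/u_k(\chi)\in1+\fm$, and Proposition \ref{unr} applies. Taking $\psi=1$, we also see that $u_K$ is a unit of $\Z_p[G]$ for every abelian $K/k$ of degree prime to $p$.

Now write $\cG_{L'}=\Delta\times P$. By assumption $P\subset H$. Let $t\in\Z_p[\Delta]^\times$ be the image of $u_{L'}$, regarded as an element of $\Z_p[\cG_{L'}]$. Its image in $\Z_p[\cG_L]$ is $u_L$. By (F3), $\ep=u_L\ep^\alg$ lies in Rubin's lattice, and (\ref{cong}) holds with $t\ep'^{\,\alg}$ in place of $\ep'$. It remains to show that
$$a:=\Phi(\ep')-t\Phi(\ep'^{\,\alg})=(u_{L'}-t)\Phi(\ep'^{\,\alg})$$
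lies in $I_H^{d+1}$. It is integral, by the assumption on $\ep'$.

Let $\chi$ be a character of $\Delta$. If $\chi$ is nontrivial on $H\cap\Delta$, then the $\chi$-component of $I_H$ is the unit ideal. Otherwise it is the augmentation ideal $I$ of $\Z_p[\chi][P]$. In that case $\chi(a)\in I$, and the $\chi$-component of $\Phi(\ep'^{\,\alg})$ lies in $I^d$. All character values of $u_{L'}-t$ lie in $\fm$, by Proposition \ref{unr}. So Lemma \ref{elem} gives $\chi(a)\in I^{d+1}$. \qed

\section{Proof of the main theorem}\label{proof}

Throughout this section we assume condition (a) of Theorem \ref{main}. For an abelian extension $K/k$ we put $x_K=\prod_v(1-c_v)$, where $v$ runs over the real places ramified in $K$.

\subsection{Cyclic towers}

\begin{lemma}\label{aux}
Let $\phi\in\cG_K$ be trivial on $K\cap k(\mu_{p^\infty})$, and let $\Sigma_0$ be a finite set of finite places containing those which divide $p$ or ramify in $K$. Put $\nu=|\mu_{p^\infty}(k)|$. For every $n\ge1$ there are primes $q_1,q_2\notin\Sigma_0$ with Frobenius $\phi$ in $K$, and a cyclic extension $E/k$ of degree $p^n$, such that $E$ is totally ramified at $q_1$ and $q_2$, unramified at all other places, and the decomposition group of each $v\in\Sigma_0$ has index at most $\nu$.
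\end{lemma}

\begin{proof}
Enlarge $\Sigma_0$ so that the $\Sigma_0$-class group of $k$ is trivial, and let $\mathcal U$ be the group of $\Sigma_0$-units. Put $K'=K(\mu_{p^n})$ and $M=K'(\mathcal U^{1/p^n})$, and let $\zeta$ generate $\mu_{p^n}$.

Since $K'/k$ is abelian, $H^1(K'/k,\mu_{p^n})$ is killed by $\sigma-1$ for every $\sigma\in\Gal(K'/k)$, hence by $\nu$. So if $a\in\mathcal U$ is a $p^n$-th power in $K'$, then $a^\nu$ is a $p^n$-th power in $k$. By Kummer theory, the homomorphism
$$\xi:a\mapsto\prod_{v\in\Sigma_0}\zeta^{\nu\ord_v(a)}$$
on $\mathcal U$ is given by some $\tau\in\Gal(M/K')$. Extend $\phi$ to $\sigma\in\Gal(M/k(\mu_{p^n}))$. Choose primes of $M$ with Frobenius $\sigma$ and $\sigma\tau$, above distinct primes $q_1,q_2\notin\Sigma_0$. The corresponding power residue symbols $\theta_i:\cO_{k_{q_i}}^\times\to\mu_{p^n}$ are surjective, and $\theta_2/\theta_1=\xi$ on $\mathcal U$. Hence $\theta_1\theta_2^{-1}\xi$ is a character of the $\Sigma_0$-ideles which is trivial on $\mathcal U$. It defines an idele class character, and we let $E$ be its class field.
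\end{proof}

\begin{proposition}\label{step1}
If $\phi\in G=\cG_K$ is trivial on $K\cap k(\mu_{p^\infty})$, then $(\phi-1)x_Ku_K$ is integral.
\end{proposition}

\begin{proof}
Fix $\Sigma_0$, take $E$ as in Lemma \ref{aux} with $n$ large, and let $E_j$ be its layer of degree $p^j$. Then $\Gal(KE/k)=G\times C_n$. Put $y=(\phi-1)x_Ku_{KE}$, and let $y_j$ be its image in $\C_p[G\times C_j]$. We check the conditions of Proposition \ref{descent} for the coefficient in $\C_p[C_n]$ of each element of $G$. The constants below do not depend on $n$, $j$ or $E$.

Let $k\subset K'\subset K$ and $M=K'E_j$ with $j\ge1$. Let $\Sigma$ be the set of places ramified in $M$, and $\Sigma'$ its subset of finite places. The quotient $X_{M,\Sigma}/X_{M,\Sigma'}$ is the sum of the modules $\Z[\cG_M]/(1-c_v)$ for the real $v\in\Sigma$. The module $X_{M,\Sigma'}$ has a bounded number $m$ of generators. Hence
\begin{equation}\label{lower}
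x_{K'}\Ann(X_{M,\Sigma'})^m\subset F_{M,\Sigma}.
\end{equation}

To check (a), let $K'/k$ be cyclic, and let $e\in\Q[G]$ be the idempotent of the characters which cut out $K'$. If $\phi$ is trivial on $K'$, then $ey=0$. Otherwise put $\beta=(\phi-1)\prod_v(\tau_v-1)$, where $v$ runs over the finite places ramified in $K'$, and $\tau_v\in\cG_{K'}$ is a nontrivial element of the inertia group. Regard $\cG_{K'}$ as a factor of $\cG_M$. Then $\tau_v$ lies in the decomposition group of $v$, and $\phi$ lies in those of $q_1$ and $q_2$. So $\beta$ kills $X_{M,\Sigma'}$. By (\ref{lower}) and Lemma \ref{fitt}, $\den(M/k)x_{K'}\beta^mu_M$ is integral once $\den(M/k)$ is finite. The element $x_{K'}\beta^m$ is fixed, and is invertible in the field $e\Q[G]$. Summing over $K'$, we find a constant $C$ such that, for $j$ beyond a fixed bound,
$$C\cdot\max_{K'}\den(K'E_j/k)\cdot y_j\in\Z_p[G\times C_j].$$
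This multiplier is $o(p^j)$. In particular $y$ has coefficients in $\Q_p$.

To check (b), take $K'=K$. Let $p^a$ be the $p$-part of $\nu|G|$. Then $\gamma^{p^a}$ lies in the decomposition group of every $v\in\Sigma'$, so $x_K(\gamma^{p^a}-1)^m\in F_{M,\Sigma}$. Let $D$ be the defect of the datum in Lemma \ref{fitt}. The endomorphism $\gamma-1$ of $D/pD$ is nilpotent. By the Cayley-Hamilton theorem, $D$ is killed by a distinguished polynomial in $\gamma-1$ of degree at most $\rk(M/k)$. Its product with $(\gamma^{p^a}-1)^m$ is distinguished of degree $o(p^j)$, and multiplies $y_j$ into $\Z_p[G\times C_j]$.

Proposition \ref{descent} now shows that $y_0=(\phi-1)x_Ku_K$ is integral.
\end{proof}

\subsection{Cyclotomic characters}

\begin{proposition}\label{step2}
For every abelian extension $K/k$, the element $x_Ku_K$ is integral.
\end{proposition}

\begin{proof}
Fix a finite Galois extension $M/\Q$ containing $K$. For each $n$, choose a prime $\ell\equiv1\pmod{2p^n}$ unramified in $M$, and let $E_n\subset\Q(\mu_\ell)$ be the real subfield of degree $p^n$, with group $C_n$. For $k'\subset M$ and a character $\chi$ of $\Gal(M/k')$, put
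$$u^{(n)}(\chi)=-\sum_{\psi\ne1}u_{k'}(\chi\psi),$$
where $\psi$ runs over the characters of $C_n$.

Let $K'/k'$ be abelian with $K'\subset M$, and put $y=x_{K'}u_{K'E_n}\in\C_p[\cG_{K'}\times C_n]$. Since $\gamma$ lies in an inertia group above $\ell\ne p$, Proposition \ref{step1} shows that $(\gamma-1)y$ is integral. So there is an integral $\lambda$ with $\psi(y)=\psi(\lambda)$ for all $\psi\ne1$. Therefore
\begin{equation}\label{approx}
-\sum_{\psi\ne1}\psi(y)\ \text{ lies in }\Z_p[\cG_{K'}]\text{ and is congruent to }1(\lambda)\text{ modulo }p^n,
\end{equation}
where $1$ is the trivial character of $C_n$. The value of this element at $\chi$ is $\chi(x_{K'})u^{(n)}(\chi)$. Taking $K'=K$, we see that it suffices to prove $u^{(n)}(\chi)\to u_{k'}(\chi)$ for every $\chi$.

From now on let $K'$ be cut out by $\chi$, so that $m_\chi=\chi(x_{K'})$ is a power of $2$. Suppose that $K'\not\subset k'(\mu_{p^\infty})$. Then Proposition \ref{step1} gives $\phi\in\cG_{K'}$ with $\chi(\phi)\ne1$ such that $(\phi-1)y$ is integral. Summing over all $\psi$, we get
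$$(\chi(\phi)-1)m_\chi\bigl(u_{k'}(\chi)-u^{(n)}(\chi)\bigr)\in p^n\cO.$$
So the convergence holds for $\chi$. If $k'=\Q$, it holds in the same way by (F2). Call $\chi$ good in these two cases.

For any $\chi$, the function $\psi\mapsto m_\chi u_{k'}(\chi\psi)$ on the nontrivial $\psi$ is an element of $\cO[C_n]/(\sum_i\gamma^i)$. By (\ref{approx}), the augmentation homomorphism from this ring to $\cO/p^n$ sends it to $m_\chi u^{(n)}(\chi)$. A relation $\sum_i\Ind\chi_i=\sum_j\Ind\chi'_j$ in $R(\Gal(M/\Q))$ remains true after twisting by $\psi$. Hence it implies
$$\prod_iu^{(n)}(\chi_i)-\prod_ju^{(n)}(\chi'_j)\longrightarrow0.$$
Apply Lemma \ref{brauer} to the subgroup of $\Gal(M/\Q)$ which fixes $M\cap\Q(\mu_{p^\infty})$. It shows that every $\chi$ occurs as $\chi_1$ in such a relation in which all the other characters are good. Their limits are nonzero, so the convergence holds for $\chi$.
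\end{proof}

Applying this to the cyclic subextensions of $K/k$, we see that $u_K\in\Q_p[G]$.

Suppose that $p$ is odd. Let $e\in\Z_p[G]$ be the idempotent of a character $s$ of the group generated by the $c_v$. Let $K'$ be the field fixed by the $c_v$ with $s(c_v)=1$. Then $e\Z_p[G]=e\Z_p[\cG_{K'}]$, and $ex_{K'}$ is a unit of this ring. So $eu_K$ is integral. By (F1), this proves Theorem \ref{main} for odd $p$.

\subsection{Real places}

Let $p=2$, and let $W\subset\cO$ be the completion of the maximal unramified extension of $\Z_2$. For a homomorphism $\alpha$ from $\Gamma_k$ to a finite abelian $2$-group $A$, and $\rho\in R(\Gamma_k)$, define $u_k(\rho;\alpha)\in\C_2[A]^\times$ by
$$\psi(u_k(\rho;\alpha))=u_k(\rho\cdot(\psi\circ\alpha))\qquad\text{for all characters $\psi$ of $A$}.$$
This is multiplicative in $\rho$ and invariant under induction. We use the same letters for restrictions to subgroups.

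We call a homomorphism \emph{even} if it kills all complex conjugations. A character with values in $\{\pm1\}$ has \emph{type $v$} if $v$ is the only real place at which it is odd. Below, $\chi$ always has values in $W$.

\begin{lemma}\label{sign}
If $\alpha$ is even, then $u_k(\chi;\alpha)\in W[A]^\times$.
\end{lemma}

\begin{proof}
Let $K$ be cut out by $\chi$, $\alpha$, and one character of type $v$ for each $v$ at which $\chi$ is odd. The corresponding $c_v$ are independent in $G$, so $\Z_2[G]\cap x_K\C_2[G]=x_K\Z_2[G]$. By Proposition \ref{step2}, $x_Ku_K=x_K\lambda$ with $\lambda$ integral. The ring homomorphism $g\mapsto\chi(g)\alpha(g)$ sends $\lambda$ to $u_k(\chi;\alpha)$, which therefore lies in $W[A]$. Every character has the form $\chi\cdot(\psi\circ\alpha)$, so all values of $u_k$ on characters lie in $\cO$. They are units by (F1).
\end{proof}

We shall use the following observation, where $B$ is a group ring of a $2$-group over $W$.
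\begin{itemize}
\item[$(*)$] The ratio of the two specializations of $f\in B[\Z/2]^\times$ lies in $1+2B$. If $f\equiv1\pmod{2^a}$, it lies in $1+2^{a+1}B$.
\end{itemize}

\begin{proposition}\label{cube}
Let $\alpha$ be even, let $n\ge1$, and let $\eta_1,\dots,\eta_n$ be characters of $\Gamma_k$ with values in $\{\pm1\}$. Then
\begin{itemize}
\item[(i)] $u_k\bigl(\chi\prod_i(1-\eta_i);\alpha\bigr)\in1+2^nW[A]$;
\item[(ii)] $u_k(\chi;\alpha\times\eta_1\times\dots\times\eta_n)\in W[A\times(\Z/2)^n]^\times$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $s_1,\dots,s_n$ be the generators of $(\Z/2)^n$. Comparing character values, we see that the element in (ii) equals
$$u_k(\chi;\alpha)\prod_{\emptyset\ne I\subset\{1,\dots,n\}}\Bigl(1+\Bigl(u_k\bigl(\chi\prod_{i\in I}(\eta_i-1);\alpha\bigr)-1\Bigr)\prod_{i\in I}\frac{1-s_i}2\Bigr).$$
So (i) for $1,\dots,n$ implies (ii) for $n$. For $n=0$, (ii) is Lemma \ref{sign}.

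We prove (i) by induction on $n$, for all $k$, $\chi$ and $\alpha$ together. If some $\eta_i$ is even, we absorb it into $\alpha$, and (i) follows from $(*)$ and the inductive hypothesis (or Lemma \ref{sign}). Since $1-\eta\eta'=(1-\eta)+\eta(1-\eta')$, we may therefore assume that each $\eta_i$ has type $v_i$ for some $v_i$, and we may choose it freely among the characters of that type.

\emph{The case $n=1$.} We omit $\alpha$ from the notation and work modulo $2$. The unit
$$\omega_{k,v}=u_k(\chi\eta)/u_k(\chi)\in\overline\F_2[A]^\times$$
does not depend on the character $\eta$ of type $v$. Let $k''/k$ be a quadratic extension, cut out by an even character $\eta''$. Choose $v''$ above $v$ and a character $\theta''$ of $\Gamma_{k''}$ of type $v''$. The representation $\Ind\theta''$ of $\Gamma_k$ has as image the dihedral group of signed $2\times2$ permutation matrices. It sends $c_v$ to $\mathrm{diag}(-1,1)$ and the other complex conjugations to $1$. The non-diagonal Klein four-subgroup defines a quadratic extension $k'/k$, whose character $\eta$ has type $v$. We have $\Ind\theta''=\Ind\theta'$ for an even quadratic character $\theta'$ of $\Gamma_{k'}$. Hence
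\begin{align*}
u_k(\chi)^2\omega_{k,v}&=u_{k'}(\chi)=u_{k'}(\chi\theta')=u_{k''}(\chi\theta'')\\
&=u_k(\chi)u_k(\chi\eta'')\,\omega_{k'',v''}=u_k(\chi)^2\omega_{k'',v''}.
\end{align*}
So $\omega_{k,v}=\omega_{k'',v''}$. The field cut out by $\alpha$ is reached by a tower of such quadratic extensions, and over that field $\omega$ is a scalar. Thus $\omega_{k,v}$ is equal to its augmentation, which is the class modulo $\fm$ of the number $u_k(\chi\eta)/u_k(\chi)$. Unramified characters are even, so the hypothesis of Proposition \ref{unr} holds by Lemma \ref{sign}. That proposition gives $\omega_{k,v}=1$.

\emph{The case $n\ge2$.} If $v_1=v_2$, take $\eta_1=\eta_2$. Since $(1-\eta_1)^2=2(1-\eta_1)$, the element in (i) is the square of an element of $1+2^{n-1}W[A]$, and we are done.

If $v_1\ne v_2$, choose $a\in k$ with $a<0$ at $v_1$, $a>1$ at $v_2$, and $0<a<1$ at the other real places. Let $\eta_1$ and $\eta_2$ cut out $k(\sqrt a)$ and $k(\sqrt{1-a})$. The field generated by the square roots of $1\pm\sqrt a$ is dihedral of degree $8$ over $k$, and cyclic over $k'=k(\sqrt{a(1-a)})$. Over $k'$ it is cut out by an even character $\theta$ of order $4$, and
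$$\Ind\theta=\Ind\theta^{-1},\qquad\Ind(1-\theta^2)=(1-\eta_1)(1-\eta_2).$$
Put $B=W[A\times(\Z/2)^{n-2}]$. By (ii) for $n-2$, the element
$$f=u_{k'}(\chi;\alpha\times\theta\times\eta_3\times\dots\times\eta_n)$$
is a unit of $B[\Z/4]$. By the first identity it has the form $f_0+f_1(s+s^{-1})+f_2s^2$, where $s$ generates $\Z/4$. So the ratio of its values at $s=1$ and $s=-1$ lies in $1+4B$. We apply $(*)$ to this ratio $n-2$ times. By the second identity, the result is (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p=2$]
Write $G=\Delta\times P$, where $P$ is the Sylow $2$-subgroup, and let $\pi:\Gamma_k\to P$ be the projection. For each real place $v$, choose a homomorphism $\eta_v:\Gamma_k\to\Z/2$ of type $v$. Then $\alpha=\pi\prod_vc_v^{\eta_v}$ is even, and $\pi$ factors through $\alpha\times(\eta_v)_v$. By Proposition \ref{cube}(ii), $u_k(\chi;\pi)\in W[P]$ for every character $\chi$ of $\Delta$. Hence $u_K\in W[G]\cap\Q_2[G]=\Z_2[G]$. It is a unit by (F1).
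\end{proof}

\section{An application}\label{appl}

\subsection{Popescu's conjecture}

Popescu's conjecture (\cite{Po}) tests $\ep$ only against homomorphisms which are defined on the full group of $S$-units. It implies the hypothesis of the following result.

\begin{corollary}\label{pop}
Suppose that for every datum we have $\Phi(\ep)\in\Z[G]$ for all $\Phi\in\bigwedge^r\Hom_{\Z[G]}(\cO_{K,S}^\times,\Z[G])$. Then the Rubin-Stark conjecture, Conjecture \ref{mrs} and the leading term conjecture hold for all abelian extensions of number fields, at every prime.
\end{corollary}

\begin{proof}
We check condition (a). Put $M=KE$, $\Lambda=\Z_p[\cG_M]$, $\mu=\mu_{p^\infty}(M)$ and $\fa=\Ann_\Lambda(\mu)$. Since $E/k$ is cyclic and unramified above $p$, the order of $\Lambda/\fa$ is bounded, and $\fa$ has a bounded number $c$ of generators.

Fix $\Sigma$. By \cite[Chapter IV, Lemme 1.1]{T}, $\fa$ is generated by the elements $\delta_q=1-\mathrm Nq\,\mathrm{Fr}_q^{-1}$, for the primes $q\notin\Sigma$ which do not divide the number of roots of unity in $M$. Take the datum of Lemma \ref{fitt} with $T=\{q\}$, and put $\widetilde U=\Z_p\otimes\cO_{M,S}^\times$. Then $\widetilde U/U\simeq\Lambda/\delta_q$, and we have an exact sequence
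$$\Hom(\widetilde U,\Lambda)\longrightarrow\Hom(U,\Lambda)\longrightarrow\Lambda/\delta_q\longrightarrow\Ext^1_\Lambda(\mu,\Lambda)\longrightarrow0.$$
So the cokernel of the first map is $\fa/\delta_q\Lambda$, which has $c$ generators and is killed by $\delta_q$. Hence $\delta_q^c\im(\ep)=\delta_q^cu_MF_{M,\Sigma}$ is contained in $\Lambda$.

In each local factor of $\Lambda$, the ideal $\fa$ is generated by $c$ of the $\delta_q$. So $\fa^{c^2}u_MF_{M,\Sigma}\subset\Lambda$. By Lemma \ref{fitt}, every defect for $M/k$ is a quotient of $\Lambda/\fa^{c^2}$, which has bounded order.
\end{proof}

\subsection{The two bounds}\label{sharp}

We finally show that the formal properties of $L$-values, the strong Stark conjecture and just one of the bounds in (a) do not imply Conjecture \ref{mrs} over a given base field. This does not rule out an improvement which uses further arithmetic input, as Theorem \ref{second} does.

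Let $p$ be odd, let $\ell\equiv1\pmod p$ be a prime, and let $\psi$ be a Dirichlet character of order $p$ and conductor $\ell$. Let $\tau$ generate a Sylow pro-$p$ subgroup of an inertia group at $\ell$. Define $t_1,t_2:R(\Gamma)\to\{\pm1\}$ by
$$t_1(\rho)=(-1)^{\langle\rho,\,\psi+\dots+\psi^{p-1}\rangle},\qquad t_2(\rho)=(-1)^{m(\rho)},$$
where $m(\rho)$ is the number of eigenvalues of $\rho(\tau)$ of order $p$. Both are Galois invariant and trivial on permutation characters. So multiplying the leading terms of Artin $L$-functions by $t_i$ preserves the Artin formalism, the class number formula and the strong Stark conjecture. It multiplies $\ep$ by the element $t_{i,K}\in\Q[G]$ with values $t_i(\chi)$.

Take $k=\Q$, where the true defects vanish. The element $t_{1,K}-1$ is supported on at most $p-1$ characters, so for $t_1$ we get $\rk\le p-1$ and $\den\le[K:\Q]$. The element $t_{2,K}$ lies in the group algebra of the image of $\langle\tau\rangle$, so for $t_2$ we get $\den\le\ell-1$ and $\rk\le[K:\Q]$.

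In both cases the congruence fails. Let $L=\Q$, and let $L'$ be cut out by $\psi$. Take $S=\{\infty,\ell,q\}$, where the prime $q$ is not a $p$-th power modulo $\ell$, and take $V=\{\infty,\ell\}$ and $V'=\{\infty\}$. Let $T$ consist of one odd prime outside $S$ which is not congruent to $1$ modulo $p$. Then $\ep$ is a $p$-adic unit times $\ell\wedge q$, and $\Rec(\ep)$ is a unit times $\ell\otimes\varphi_\ell(q)\ne0$. By \cite[Theorem 2.17]{Sa}, the right hand side of (\ref{cong}) is nonzero for some $\Phi$. Each $t_i$ fixes $\ep$ and changes the sign of $\ep'$. Since the true elements satisfy (\ref{cong}), the modified ones do not.

\begin{thebibliography}{BBDS}
\bibitem[AV]{AV} Y. Amice and J. V\'elu, \emph{Distributions $p$-adiques associ\'ees aux s\'eries de Hecke}, Ast\'erisque 24--25 (1975).
\bibitem[AT]{AT} E. Artin and J. Tate, \emph{Class field theory}, AMS Chelsea, 2009.
\bibitem[BB]{BB} D. Bullach and D. Burns, \emph{On Euler systems and Nekov\'a\v r-Selmer complexes}, arXiv:2509.13894.
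\bibitem[BBDS]{BBDS} D. Bullach, D. Burns, A. Daoud and S. Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, arXiv:2111.14689.
\bibitem[B1]{B1} D. Burns, \emph{Equivariant Tamagawa numbers and Galois module theory I}, Compositio Math. 129 (2001).
\bibitem[B2]{B2} D. Burns, \emph{Congruences between derivatives of abelian $L$-functions at $s=0$}, Invent. Math. 169 (2007).
\bibitem[BF]{BF} D. Burns and M. Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem[BG]{BG} D. Burns and C. Greither, \emph{On the equivariant Tamagawa number conjecture for Tate motives}, Invent. Math. 153 (2003).
\bibitem[BKS]{BKS} D. Burns, M. Kurihara and T. Sano, \emph{On zeta elements for $\mathbb G_m$}, Doc. Math. 21 (2016); arXiv:1407.6409.
\bibitem[BKS2]{BKS2} D. Burns, M. Kurihara and T. Sano, \emph{Iwasawa theory and zeta elements for $\mathbb G_m$}, arXiv:1506.07935.
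\bibitem[BMS]{BMS} D. Burns, D. Macias Castillo and S. Seo, \emph{On Weil-Stark elements, I: general properties}, arXiv:2111.11109.
\bibitem[DKS]{DKS} S. Dasgupta, M. Kakde and J. Silliman, \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field}, arXiv:2312.09849.
\bibitem[DH]{DH} P. Deligne and G. Henniart, \emph{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).
\bibitem[F]{F} M. Flach, \emph{On the cyclotomic main conjecture for the prime $2$}, J. Reine Angew. Math. 661 (2011).
\bibitem[I]{I} I. M. Isaacs, \emph{Character theory of finite groups}, Academic Press, 1976.
\bibitem[MR]{MR} B. Mazur and K. Rubin, \emph{Refined class number formulas for $\mathbb G_m$}, J. Th\'eor. Nombres Bordeaux 28 (2016).
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
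\bibitem[Pa]{Pa} I. B. S. Passi, \emph{Group rings and their augmentation ideals}, Lecture Notes in Math. 715, Springer, 1979.
\bibitem[Po]{Po} C. D. Popescu, \emph{Base change for Stark-type conjectures ``over $\Z$''}, J. Reine Angew. Math. 542 (2002).
\bibitem[R]{R} K. Rubin, \emph{A Stark conjecture ``over $\Z$'' for abelian $L$-functions with multiple zeros}, Ann. Inst. Fourier 46 (1996).
\bibitem[Sa]{Sa} T. Sano, \emph{Refined abelian Stark conjectures and the equivariant leading term conjecture of Burns}, Compositio Math. 150 (2014); arXiv:1406.4623.
\bibitem[T]{T} J. Tate, \emph{Les conjectures de Stark sur les fonctions $L$ d'Artin en $s=0$}, Progr. Math. 47, Birkh\"auser, 1984.
\end{thebibliography}

\end{document}
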